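\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}

\title[Density of Stationary Integral Varifolds]{Stationary Varifolds in Closed Riemannian Manifolds:\\ Density of the Integral Ones in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 49Q05, 53C42}
\keywords{Stationary varifolds, integral varifolds, equidistribution, isoperimetric inequalities}

\begin{document}

\begin{abstract}
B.~White asked whether a compact $k$-convex manifold that contains a nonzero stationary $k$-varifold also contains an integral one. Bangert and R\"ottgen found counterexamples with convex boundary. We show that on a closed manifold the integral varifolds account for all the others: for every Riemannian metric, and in every dimension and codimension, each stationary varifold is a weak limit of multiples of stationary integral varifolds. In particular, every closed Riemannian $n$-manifold contains an equidistributed sequence of stationary integral $k$-varifolds for each $1\le k\le n-1$. We also obtain a form of White's alternative for isoperimetric inequalities that holds in every codimension.
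\end{abstract}

\maketitle

\section{Introduction}

By the work of Almgren and Pitts \cite{Almgren,Pitts}, a closed Riemannian $n$-manifold contains a nonzero stationary integral $k$-varifold for each $1\le k\le n-1$. Much more is known at the two ends of this range. For $3\le n\le 7$ there are infinitely many closed minimal hypersurfaces \cite{MN,Song}. For generic metrics they are dense \cite{IMN}, and some sequence of them equidistributes \cite{MNS}. Generic density and equidistribution also hold for stationary geodesic nets \cite{LS,LiS,Staffa}. These generic results use the asymptotics of the volume spectrum, cf.~\cite{LMN}. For $2\le k\le n-2$ we know of no density or equidistribution theorem, even for generic metrics.

General stationary varifolds, on the other hand, are the positive solutions of a linear equation, and they are plentiful. White \cite[Theorem 2.3]{White} showed that they are precisely the obstruction to an isoperimetric inequality. He asked whether, in a compact $k$-convex manifold, this obstruction can always be taken to be integral \cite[Remark 2.8]{White}. Bangert and R\"ottgen \cite{BR} showed that it cannot. They constructed a strictly convex $4$-ball whose only stationary $1$-varifold, up to scale, is spread over an irrational foliation of a torus.

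We prove that the gap between the two classes disappears in a closed manifold.

\begin{theorem}
Let $M$ be a closed, connected, smooth Riemannian $n$-manifold, and let $1\le k\le n-1$. For every stationary $k$-varifold $V$ in $M$ there are stationary \textbf{integral} $k$-varifolds $V_j$ in $M$ and positive integers $N_j$ such that $V_j/N_j\to V$ weakly.
\end{theorem}

There is no assumption on the metric, and the $V_j$ are exactly stationary for it. In Section \ref{sec:appl} we deduce that some sequence of stationary integral $k$-varifolds equidistributes in the Grassmann bundle of $M$. We also show that a compact domain in $M$ fails to satisfy an isoperimetric inequality if and only if stationary integral varifolds of $M$ concentrate on it. The $V_j$ may have singularities and multiplicities; we make no claim about smooth closed minimal submanifolds.

Here is the idea of the proof. We may assume that $V$ is diffuse and that its second variation is nondegenerate up to Killing fields. We approximate $V$ by a finite complex with rational weights, whose cells are tied together by a few additional cells of small total mass. Among the Lipschitz images of this complex we minimize mass, subject to the condition that the first variation vanish on a fixed finite-dimensional space of vector fields. This is a natural constraint in the sense of Nehari \cite{Nehari}, so a local minimizer is stationary. Local minimality also makes a multiple of it integral.

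The main difficulty is to show that a local minimizer exists. Area controls neither the derivative nor the displacement of a map, and the complex can be collapsed altogether. We show that, in the limit of fine complexes, the identity is isolated among the constrained configurations of no greater mass. This step owes something to Choe's theorem that stationary polyhedra minimize area under deformations \cite{Choe}, and to White's minimax characterization of nondegenerate minimal submanifolds \cite{White2}. No min-max theory is used.

\tableofcontents

\section{The Second Variation}\label{sec:second}

We refer to \cite{Simon,Federer} for varifolds and currents. A $k$-varifold is a finite Borel measure $V$ on the bundle $G(M)$ of tangent $k$-planes. Its weight is $\|V\|$, its mass is $\M(V)$, and $\delta V(X)=\int\dv_SX\,dV$. Images of varifolds are counted with multiplicity. Let $L$ be the varifold with weight $\operatorname{vol}_M$ that is uniformly distributed in each fibre. It is stationary, since $\delta L(X)=\frac kn\int\dv X=0$.

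Let $\varphi^X_t$ be the flow of $X$. For stationary $V$, the bilinear form $\delta^2V(X,Y)=\frac d{dt}\big|_{0}\,\delta(\varphi^X_{t\#}V)(Y)$ is symmetric, and its kernel contains the space $\mathfrak k$ of Killing fields. If $(\mathsf e_j)$ is an orthonormal basis of $S$, then
\begin{multline}\label{eq:second}
\delta^2V(X,X)=\int\Big(|b_X|^2+(\dv_SX)^2-\sum_{j,l}\langle\nabla_{\mathsf e_j}X,\mathsf e_l\rangle\langle\nabla_{\mathsf e_l}X,\mathsf e_j\rangle\\
-\sum_j\langle R(X,\mathsf e_j)\mathsf e_j,X\rangle\Big)\,dV,
\end{multline}
where $b_X=\sum_j\mathsf e_1\wedge\dots\wedge(\nabla_{\mathsf e_j}X)^\perp\wedge\dots\wedge\mathsf e_k$.

Fix finitely many charts, each defined on a neighborhood of $[-4,4]^n$, such that the cubes $(-1,1)^n$ cover $M$. For a set $I$ of $k$ indices let $e_I$ be the coordinate $k$-vector, and let $|e_I|$ be its Riemannian norm. Fix $0\le\chi_0\in C_c^\infty((-4,4)^n)$ with $\chi_0=1$ near $[-3,3]^n$. The \emph{grid varifold} is
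\[
V^{gr}(f)=\sum_{\text{charts}}\sum_I\int f(x,\operatorname{span}e_I)\,\chi_0\,|e_I|\,dx .
\]
We call a stationary varifold $V$ \emph{admissible} if it has the following properties:
\begin{enumerate}[(V1)]
\item $V=\rho L+\epsilon V^{gr}$, where $\rho$ is smooth and positive and $\epsilon>0$ is rational.
\item The kernel of $\delta^2V$ is $\mathfrak k$.
\end{enumerate}

\begin{proposition}\label{prop:dense}
Every stationary $k$-varifold in $M$ is a weak limit of admissible ones.
\end{proposition}

This is proved in the appendix. It reduces the Theorem to admissible $V$.

\begin{fact}\label{fact:garding}
If $V$ is stationary and satisfies (V1), then $\delta^2V(X,X)\ge c\|X\|_{H^1}^2-C\|X\|_{L^2}^2$ for some $c>0$.
\end{fact}

\begin{proof}
An endomorphism that preserves all $k$-planes is a multiple of the identity. So $\int|b_X|^2dV$ controls the $L^2$-norm of the trace-free part $\nabla^\circ X$ of $\nabla X$. The operator $\nabla^\circ$ has injective symbol. The next two terms of \eqref{eq:second} give a combination of $2\times2$ minors of $\nabla X$ with smooth coefficients. After an integration by parts they are bounded by $C\|X\|_{H^1}\|X\|_{L^2}$.
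\end{proof}

\begin{fact}\label{fact:Y}
Let $V$ be admissible. There is a finite-dimensional space $\Y$ of smooth vector fields, invariant under isometries, on which $\delta^2V$ is nondegenerate and which has the following property. If $X\in H^1$, $\delta^2V(X,\Y)=0$ and $\delta^2V(X,X)\le0$, then $X\in\mathfrak k$.
\end{fact}

\begin{proof}
Let $\Y_l$ be the $L^2$-projection to $\mathfrak k^\perp$ of the sum of the first $l$ eigenspaces of $\nabla^*\nabla$. Suppose that for each $l$ the last property fails for some $X_l\in\mathfrak k^\perp$ with $\|X_l\|_{L^2}=1$. By Fact \ref{fact:garding} a subsequence converges to a nonzero element of $\mathfrak k^\perp$ in the kernel of $\delta^2V$, contrary to (V2). Nondegeneracy follows from the last property.
\end{proof}

\section{The Complexes}\label{sec:complex}

From now on $V$ is admissible, $m=\M(V)$, and $M$ is isometrically embedded in some $\R^N$. Let $\G\subset\R^N\times\Lambda_k\R^N$ be the bundle of unit simple $k$-vectors tangent to $M$.

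The space of \emph{labels} $\A$ is the disjoint union of $\G$ and of cubes $\A_I=[-4,4]^n$, one for each chart and each $I$. We omit the chart from the notation. A label $\lambda$ determines a point $(x,\xi)\in\G$; on $\A_I$ we put $\xi=e_I/|e_I|$. By (V1), $V$ is the image of a measure $v$ on $\A$ that is smooth and positive on $\G$ and equals $\epsilon\chi_0|e_I|\,dx$ on $\A_I$. Write $v=\int v_x\,d\!\operatorname{vol}(x)$. A smooth function $f$ on $\A$, possibly vector valued, is \emph{balanced} if
\[
\int\xi\otimes f(\lambda)\,dv_x(\lambda)=0\qquad\text{for all }x\in M.
\]

For small dyadic $h$ we define measures $v_h\to v$ on $\A$. Each $v_h$ is a finite sum of Riemannian area measures of oriented $k$-cubes, with nonnegative rational weights.
\begin{itemize}
\item On $\A_I$ we take the $k$-faces of the grid $h\mathbb Z^n$ that are parallel to $e_I$. The weight of a face is $\epsilon h^{n-k}(\chi_0+O(h))$, and it is exactly $\epsilon h^{n-k}$ in $[-3,3]^n$.
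\item On $\G$ we use a partition of unity to write $v$ as an integral, over the oriented affine $k$-planes of the charts, of area measures with smooth compactly supported weights. We replace this integral by Riemann sums, and the weight on each plane by a step function on cubes of side $h$, with error $O(h)$.
\end{itemize}
For a smooth function $f$ on $\A$, let $z_h(f)$ be the real $k$-chain in which each cube has its weight times the value of $f$ at its centre as coefficient. The masses of $z_h(f)$ and $\partial z_h(f)$ are bounded as $h\to0$.

Now we tie the cubes together. Choose balanced functions $f_1,f_2,\dots$, each supported over a compact subset of one of the cubes $(-4,4)^n$, whose span is uniformly dense in the real balanced functions. Then $z_h(f_l)\to0$ weakly, and hence in the flat norm \cite[4.2.17]{Federer}. In the chart, $z_h(f_l)$ can be deformed into a polyhedral chain by a piecewise smooth homotopy that sweeps out arbitrarily little mass, also along the boundary. The flat norm of a polyhedral chain can be computed with polyhedral chains \cite[4.2.23]{Federer}. So there are finite real combinations $R_{h,l}$ of smooth $k$-cells with
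\[
\partial R_{h,l}=\partial z_h(f_l),
\]
whose total weighted area $a_{h,l}$ tends to $0$ with $h$. Choose $l(h)\to\infty$ so slowly that $l(h)\sum_{l\le l(h)}a_{h,l}\to0$. Let $F_h$ be the varifold formed by the cells of the $R_{h,l}$ with $l\le l(h)$. As the weight of a cell we take a rational number between $l(h)$ and $2l(h)$ times the absolute value of its coefficient. Then $\M(F_h)\to0$.

A \emph{configuration} is a pair $c=(\mu,\tau)$, where $\mu$ is a finite measure on $\A\times\G$ and $\tau$ is a $k$-varifold. We denote the points of $\A\times\G$ by $(\lambda;y,\eta)$. Let $V(c)$ be the sum of $\tau$ and of the varifold obtained by projecting $\mu$ to the second factor, and put $\M(c)=\M(V(c))$. A Lipschitz map $\varphi:M\to M$ defines a configuration $c_{h,\varphi}$ by $\tau=\varphi_\#F_h$ and
\begin{equation}\label{eq:mu}
\int f\,d\mu=\int f\Big(\lambda;\varphi(x),\frac{d\varphi(\xi)}{|d\varphi(\xi)|}\Big)\,|d\varphi(\xi)|\,dv_h(\lambda).
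\end{equation}
Here $d\varphi$ is the derivative along the cube. If $N_h$ is a common denominator of all weights, then $N_hV(c_{h,\varphi})$ is an integral varifold, carried by a compact set of finite $\mathcal H^k$-measure.

Let $\K_h$ be the weak closure of the set of all $c_{h,\varphi}$. Let $\K_0$ be the set of weak limits of sequences $c_{h,\varphi_h}$ with $h\to0$. Diffeomorphisms of $M$ act on these sets by composition on the left. The identity maps converge to $c_*=(\mu_*,0)$, where $\mu_*$ is the image of $v$ under $\lambda\mapsto(\lambda;x,\xi)$. We put
\[
\Delta=|(y,\eta)-(x,\xi)|,\qquad E(c)=\int\Delta^2d\mu+\M(\tau),\qquad E^*(c)=\min_{\gamma\in\operatorname{Isom}(M)}E(\gamma c).
\]

Every $(\mu,\tau)\in\K_0$ has the following two properties. In integrals against $\mu$, forms are always evaluated at $y$.
\begin{enumerate}[(L1)]
\item If $\lambda\mapsto\theta_\lambda$ is a balanced family of exact $k$-forms on $M$, smooth in $(\lambda,y)$, then $\int\theta_\lambda(\eta)\,d\mu=0$.
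\item Let $K$ be a set of $k+1$ indices, and let $x\mapsto\theta_x$ be a smooth family of exact $k$-forms on $M$ that vanishes outside a compact subset of $(-3,3)^n$. Then, with the signs given by $e_K=\pm\, e_a\wedge e_{K\setminus a}$,
\[
\sum_{a\in K}\pm\int_{\A_{K\setminus a}\times\G}(\partial_{x_a}\theta_x)(\eta)\,d\mu=0 .
\]
\end{enumerate}
To see (L1), let $\theta$ be exact. Then $\varphi^*\theta$ has the same integral over $z_h(f_l)$ as over $R_{h,l}$, and the latter is at most $\sup|\theta|\,\M(\tau)/l(h)$ in absolute value. This proves (L1) for $f_l\theta$. The general case follows by expanding $\theta_\lambda$ in exact eigenforms of the Hodge Laplacian. For (L2), note that $\varphi^*\theta_{x_0}$ integrates to zero over the boundary of the grid cube with corner $x_0$ and directions $K$. Sum over $x_0$, multiply by $\epsilon h^{n-k-1}$, and let $h\to0$.

We need one more consequence of the last identity. Write $x=(x',x'')$, where $x'$ consists of the coordinates in $I$. For $z\in(-3,3)^{n-k}$ let $D_z$ be the part of the grid plane $x''=h\lfloor z/h\rfloor$ in $[-3,3]^n$. Define $\mu_{I,z}$ by \eqref{eq:mu}, with the area measure of $D_z$ in place of $v_h$. Thus $\mu=\epsilon\int\mu_{I,z}\,dz$ on this part of $\A_I$. Let $\theta_x$ be a smooth family of exact forms that vanishes for $x'$ outside a compact subset of $(-3,3)^k$. Summing only over the cubes between two neighboring planes, we bound the total variation in $z$:
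\begin{equation}\label{eq:BV}
\operatorname{Var}\Big(z\mapsto\int\theta_x(\eta)\,d\mu_{I,z}\Big)\le C\int\sup_{|\tilde x-x|\le Ch}|\partial_x\theta_{\tilde x}(y)|\,d\mu .
\end{equation}
The estimate is made for each pair of neighboring planes. So it also holds for the supremum of the absolute values of a family of such functions, each shifted by a constant, if the supremum over the family is taken inside the integral on the right.

\section{Constrained Minimizers}\label{sec:min}

The following statement is the heart of the proof. We prove it in Section \ref{sec:isol}.

\begin{proposition}\label{prop:isol}
There is $r_0>0$ with the following property. If $c\in\K_0$ satisfies
\[
\delta V(c)|_\Y=0,\qquad m/2\le\M(c)\le m,\qquad E^*(c)\le r_0^2,
\]
then $\gamma c=c_*$ for some isometry $\gamma$.
\end{proposition}

We first show how it implies the Theorem. We use the Federer--Fleming projection \cite[4.2.9]{Federer}, in the form for sets and varifolds used in \cite{DS,DeRosa}. The centres of the successive radial projections are chosen by averaging, which can be done for two measures at once.

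\begin{fact}\label{fact:FF}
Divide a cube $Q\subset\R^n$ into congruent subcubes, and let $\Sigma$ be the union of $\partial Q$ and of their $k$-faces. Let $Z$ be an integral varifold carried by a compact set $A\subset Q$ with $\mathcal H^k(A)<\infty$. Given two Borel sets, there is a Lipschitz map $Q\to Q$ that fixes $\Sigma$, maps $A$ into $\Sigma$, keeps each point of $A$ in the subcubes containing it, and increases the mass of the restriction of $Z$ to either Borel set at most by a factor $C(n)$.
\end{fact}

After this projection, suppose that the multiplicity has mean less than $l+1$ on a $k$-face $F\not\subset\partial Q$, where $l$ is an integer. Then it has a Lebesgue point in $F$ with value at most $l$. Expand a small cube around this point onto $F$, and push the rest of $F$ into $\partial F$. This makes the mean at most $l$, up to an arbitrarily small error, and it fixes the rest of $\Sigma$. We call this \emph{rounding} on $F$. It extends to a Lipschitz map of $Q$.

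\begin{proof}[Proof of the Theorem]\hfill

{\bfseries Step 1:} We find a constrained local minimizer.

Let $\mathcal C_h$ be the compact set of all $c\in\K_h$ with
\[
\delta V(c)|_\Y=0,\qquad m/2\le\M(c)\le2m,\qquad E^*(c)\le r_0^2 .
\]
For a configuration $c$ define $\Phi_c:\Y\to\Y^*$ by $\Phi_c(Y)=\delta V(\varphi^Y_1c)|_\Y$. This map depends continuously on $c$ in $C^2_{loc}$. We have $\Phi_{c_*}(0)=0$, and $D\Phi_{c_*}(0)=\delta^2V|_\Y$ is invertible. Since $c_{h,\mathrm{id}}\to c_*$, the inverse function theorem gives elements of $\mathcal C_h$ that converge to $c_*$.

Let $c_h$ minimize mass in $\mathcal C_h$. Every limit of the $c_h$ satisfies the hypotheses of Proposition \ref{prop:isol}. Since $\mathcal C_h$ is invariant under isometries, we may assume that $c_h\to c_*$. In particular, $V(c_h)\to V$. Fix $h$ so small that the inequalities defining $\mathcal C_h$ are strict at $c_h$ and that $D\Phi_{c_h}(0)$ is invertible. It remains to show that $W=N_hV(c_h)$ is stationary and integral.

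\vspace{1ex}
{\bfseries Step 2:} $W$ is stationary.

For $c\in\K_h$ near $c_h$ there is $Y\in\Y$ with $|Y|\le C|\Phi_c(0)|$ and $\varphi_1^Yc\in\mathcal C_h$. By Taylor's formula, $\M(\varphi_1^Yc)\le\M(c)+|\Phi_c(0)||Y|+C|Y|^2$. Hence
\begin{equation}\label{eq:almost}
\M(c)\ge\M(c_h)-C|\Phi_c(0)|^2 .
\end{equation}
For $c=\varphi^X_tc_h$ with arbitrary $X$, the error term is $O(t^2)$. So $\delta W(X)=0$.

\vspace{1ex}
{\bfseries Step 3:} $W$ is integral.

Write $c_h=\lim c_{h,\varphi_j}$ and $W_j=N_hV(c_{h,\varphi_j})$. Let $Q_R=[-R,R]^n$ in normal coordinates at a point. By monotonicity, $\|W\|(Q_R)\le CR^k$. Suppose that the Lipschitz maps $\psi_j$ map $Q_R$ into itself and fix its complement. A limit of $c_{h,\psi_j\circ\varphi_j}$ agrees with $c_h$ where $y\notin Q_R$. If it has smaller mass, it differs from $c_h$ by at most $2\|W\|(Q_R)$ in total variation. So for small $R$, \eqref{eq:almost} gives
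\begin{equation}\label{eq:gain}
\M(W)-\liminf_j\M(\psi_{j\#}W_j)\le C\,\|W\|(Q_R)^2 .
\end{equation}

At $\|W\|$-almost every point we have $\|W\|(Q_{2R})\le2^{n+1}\|W\|(Q_R)$ for a sequence $R\to0$. Suppose that the $k$-density of $W$ vanishes at such a point of its support. Fix a large integer $p$. Among the $p$ layers of width $R/p$ between $Q_R$ and $Q_{2R}$, one has mass at most $C(n)\|W\|(Q_R)/p$. Apply Fact \ref{fact:FF} with mesh $R/p$ to the part of $W_j$ in the cube $Q$ of which this is the outer layer. For small $R$ and large $j$ we can then round with $l=0$ on all faces not in $\partial Q$. What remains in $Q$ comes from the outer layer. So if $p$ is large, we have removed half of $\|W\|(Q)$, contrary to \eqref{eq:gain}. Thus the density is positive almost everywhere, and $W$ is rectifiable by Allard's theorem \cite[42.4]{Simon}.

Now consider a point where $W$ has tangent plane $P=\R^k\times\{0\}$ with multiplicity $\Theta$. Let $\zeta$ be a cutoff function that is $1$ on $Q_1$ and is supported in $Q_2$. The map $(y',y'')\mapsto(y',(1-\zeta(y/R))y'')$ fixes $P$, so it changes the mass of $W$ by $o(R^k)$. For large $j$, the image of $W_j$ has mass $o(R^k)$ in $Q_R\setminus P$, and mass $(\Theta+o(1))R^k$ on $F=[0,R]^k\times\{0\}$. Apply Fact \ref{fact:FF} in $Q_R$ with mesh $R$; this costs $o(R^k)$. Then round on $F$ with $l=\lfloor\Theta\rfloor$. The total gain is at least $(\Theta-\lfloor\Theta\rfloor-o(1))R^k$. By \eqref{eq:gain} it is $O(R^{2k})$. So $\Theta$ is an integer.
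\end{proof}

\section{Isolation of the Identity}\label{sec:isol}

We begin with an outline of the proof of Proposition \ref{prop:isol}. We rescale a sequence of configurations of small excess. In Step 1 the linear identities (L1) and (L2) give compactness of the first two moments of the displacement. These identities also hold for multiples and averages of configurations, which can have smaller mass. Steps 2--5 exclude such behaviour by using that the image of each grid plane has integer multiplicity. In Step 6 we construct calibrating forms. In Step 7 the rescaled displacement is shown to converge to a vector field to which Fact \ref{fact:Y} applies.

\begin{proof}[Proof of Proposition \ref{prop:isol}]
Let $c_i=(\mu_i,\tau_i)\in\K_0$ satisfy the first two hypotheses, and let $E(c_i)=E^*(c_i)\le r_i^2$, where $0<r_i\to0$. We will show that, along a subsequence,
\begin{equation}\label{eq:goal}
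c_i\to c_*\qquad\text{and}\qquad E(c_i)=o(r_i^2).
\end{equation}
This suffices. The choice $r_i^2=E^*(c_i)$ excludes small positive values of $E^*$, and a constant sequence treats the case $E^*=0$. We drop the index $i$, and we pass to subsequences without comment.

Write $|u|=\operatorname{dist}(x,y)$. If this distance is small, let $u=\exp_x^{-1}y$, and let $\xi+b$ be the parallel translate of $\eta$ to $x$. Then $|u|+|b|$ is comparable to $\Delta$. In a chart we write $w=y-x=u+O(|u|^2)$.

The letter $d$ denotes a small dyadic number. A quantity is $o_*(1)$ if its absolute value satisfies $\lim_{d\to0}\limsup_{i\to\infty}=0$. Constants $C$ do not depend on $i$ or $d$. The images of $r^{-2}|u|^2\mu$ under the function $|u|$ converge to a finite measure $\kappa$ on $[0,\infty)$. Put $\vartheta(d)=d+\kappa([d/C_0,C_0d])$, with a large constant $C_0$ depending on the charts. For fixed $d$ and large $i$,
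\begin{equation}\label{eq:errors}
\int_{|u|\le C_0d}|u|^2\Delta\,d\mu+\int_{d/C_0\le|u|\le C_0d}|u|^2d\mu\le C\vartheta(d)\,r^2 .
\end{equation}
The sum of $\vartheta(d)$ over dyadic $d<1$ is finite. So $\vartheta(d)\to0$, and $\vartheta(d)\log(1/d)\to0$ along some sequence.

\vspace{1ex}
{\bfseries Step 1:} The moments converge strongly.

Fix a chart. For a polynomial $q$ on $\R^n$ of degree at most $2$, let $\nu^q$ be the projection to $\A$ of $1_{|u|\le d}\,q(w/r)\,\mu$. We claim that there are functions $m^q\in L^1_{loc}((-3,3)^n)$ such that, in total variation over compact subsets,
\begin{equation}\label{eq:moments}
\|\nu^q-m^q(x)\,v\|=o_*(1),
\end{equation}
and that $m^1$ is a constant $t$.

Let $f$ be smooth on $\A$, with $|f|\le1$ and support over $(-3,3)^n$. Let $\bar f(x)$ be its mean with respect to $v_x$. Lemma \ref{lem:alg} of the appendix gives a balanced family of closed polynomial forms $\theta_\lambda$ with $\theta_\lambda(\xi)=(f-\bar f)q$. Let $\beta_\lambda$ be the radial primitive of $\theta_\lambda$. Here and below, $\zeta$ is a cutoff function that is $1$ on the ball of radius $1/2$ and is supported in the unit ball. Apply (L1) to $d_y\big(\zeta(w/d)\,r\beta_\lambda(w/r)\big)$, where $\beta_\lambda(w/r)$ means that the coefficients are evaluated at $w/r$. Replacing $\eta$ by $\xi$ and using \eqref{eq:errors}, we obtain
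\[
\Big|\int(f-\bar f)\,d\nu^q\Big|\le C\vartheta(d),\quad\text{and even}\quad\le Cr/d\ \text{ if }\deg q\le1 .
\]
These bounds are uniform in $f$. So, up to these errors in total variation, $\nu^q=N^q(x)\,v$, where $N^q\,dx$ is a measure on the cube. It depends linearly on $q$, and it is nonnegative if $q\ge0$.

Let $\Gamma$ be a polynomial of degree at most $3$ with $\Gamma(0)=0$, and put $H(w)=\zeta(w/d)\,r\,\Gamma(w/r)$. For indices $j\ne l$ choose a set $J$ of $k-1$ other indices. Apply (L2) with $K=\{j,l\}\cup J$ and $\theta_x=\psi(x)\,d_y(H\,dy^J)$. If $\eta$ is replaced by $\xi$, only the terms $a=j$ and $a=l$ remain. We obtain
\begin{equation}\label{eq:curl}
\Big|\int\partial_j\psi\,N^{\partial_l\Gamma}-\partial_l\psi\,N^{\partial_j\Gamma}\,dx\Big|\le C\vartheta(d)\sup|\nabla\psi|+\frac Cd\sup|\psi| .
\end{equation}
Indeed, the errors containing $\nabla\psi$ are bounded as before. In those containing $\psi$ we have $|\nabla^2H|\le C(r+|w|)/r^2$. So replacing $\eta$ by $\xi$ costs $C$, and the cutoff costs $C/d$. What remains is $r^{-1}$ times the difference between the moments of $\partial_j\partial_l\Gamma$ on two components of $\A$, each divided by $|e_I|$. This is at most $C/d$, because $\partial_j\partial_l\Gamma$ has degree at most $1$. If $\Gamma$ is linear, all errors tend to $0$. So the weak limit of $N^1$ is constant.

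Inequality \eqref{eq:curl} says that $N=(N^q)_q$ solves a first order system with constant coefficients,
\[
\mathcal DN=\dv E_1+E_2,\qquad\|E_1\|\le C\vartheta(d),\qquad\|E_2\|\le C/d .
\]
The symbol of $\mathcal D$ is injective, since every nonzero directional derivative maps the cubic polynomials onto the quadratic ones. We now argue as in Allard's strong constancy lemma \cite{Allard}, see also \cite{DPR}. Multiply by a cutoff function $\chi\ge0$, and invert $\mathcal D$ by the Fourier transform. This gives $\chi N^q=s_1+s_2$. Here $s_1$ is a singular integral of $\chi E_1$, and $s_2$ is the convolution of a measure of mass at most $C/d$ with a kernel of degree $1-n$. For fixed $d$, the functions $s_2$ are precompact in $L^1_{loc}$, and they are bounded by $C/d$ in $L^p_{loc}$ for some $p>1$.

To estimate $s_1$ we may first mollify, since the bounds are uniform. Then $s_1$ has weak $L^1$-norm at most $C\vartheta(d)$. If $q\ge0$, its negative part is at most $|s_2|$. So on bounded sets
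\[
\int(s_1)_-\le C\int_0^\infty\min\{1,\vartheta(d)/s,(d\,s)^{-p}\}\,ds\le C\vartheta(d)\log(1/d).
\]
The integral of $s_1$ against a fixed test function is $O(\vartheta(d))$. Hence the same bound holds for $\int|s_1|$. It tends to $0$ along a sequence of scales. On the other hand, $\limsup_i$ of the distance between the measures $\nu^q$ for two scales tends to $0$ with these scales, since $\kappa((0,d])\to0$. A diagonal argument gives \eqref{eq:moments} for $q\ge0$, and then for all $q$ by linearity.

Since $M$ is connected, $t$ does not depend on the chart. Thus $c_i\to tc_*$, and $1/2\le t\le1$.

\vspace{1ex}
{\bfseries Step 2:} Most boxes are mapped with degree one, and $t=1$.

Choose $c_{h_i,\varphi_i}$, with $h_i\to0$, at distance at most $r_i^3$ from $c_i$ in the norm dual to the Lipschitz functions. By \eqref{eq:BV}, for fixed $i$ and a fixed family $\theta_x$, the functions $z\mapsto\int\theta_x(\eta)\,d\mu_{I,z}$ converge in $L^1$ along a sequence that approximates $c_i$. Their limit is the corresponding marginal of $\mu_i/\epsilon$. So we may also require that these functions be $o(1)$-close in $L^1$ to the marginals, for the countably many families used in Step 5. In Steps 2--5, $\mu_{I,z}$ refers to $\varphi=\varphi_i$.

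Put $e(z)=\int\Delta^2d\mu_{I,z}$. Then $\int e\,dz\le Cr^2$. For each $I$ there are sets $\mathcal G_I$ of \emph{good} planes, with complements of measure tending to $0$, such that:
\begin{itemize}
\item $e\le r^2|\log r|$ on $\mathcal G_I$, and the functions $r^{-2}e\,1_{\mathcal G_I}$ are uniformly integrable;
\item uniformly for $z\in\mathcal G_I$, and locally in $(-3,3)^k$, the difference between $\mu_{I,z}$ and $t$ times the measure defined by the identity map tends weakly to $0$.
\end{itemize}
The first property follows from the biting lemma \cite{BC}. For the second, apply \eqref{eq:BV} to $\chi(x')\theta$, where $\theta$ is exact and equals $dy^I$ on $[-4,4]^n$. The resulting functions of $z$ are bounded in $BV$ and converge weakly to $t\int\chi$. So they converge in $L^1$. Now use countably many $\chi$, together with $e\to0$.

A \emph{box} $Z$ is the boundary of a $(k+1)$-cube made of grid cubes, inside a fixed compact subset of $(-3,3)^n$. Corners given by real parameters are rounded to the grid. A box is good if all its faces lie in good planes. Let $e(Z)$ be the sum of the values of $e$ for these planes.

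Fix $s>0$, and let $Z$ be a good box of side at least $10s$. The integral cycle $\varphi_\#Z$ has mass at most $C_se(Z)$ outside the $s/4$-neighborhood of $Z$. Slice it at a distance between $s/4$ and $s/2$ from $Z$, with a slice of mass at most $C_se(Z)$. Fill this slice by the isoperimetric inequality \cite[4.2.10]{Federer}; for $k=1$ the slice is zero. This gives integral cycles with
\begin{equation}\label{eq:split}
\varphi_\#Z=T'+T'',\qquad\M(T'')\le C_s\,e(Z),
\end{equation}
where $T'$ lies in the $s$-neighborhood of $Z$. There $T'$ is homologous to an integer multiple of $Z$. But $T'-tZ\to0$ weakly. So this integer is $t$, and $t=1$. In particular, $c_i\to c_*$.

The cycle $T''$ bounds a current of mass at most $C_se(Z)^{1+1/k}=o(r^2)$ in $\R^N$. Hence, uniformly over good boxes and over $k$-forms $\omega$ that are closed on the $s$-neighborhood of $Z$,
\begin{equation}\label{eq:box}
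\int_Z\varphi^*\omega=\int_Z\omega+o(r^2)\,\|\omega\|_{C^1}.
\end{equation}

\vspace{1ex}
{\bfseries Step 3:} The displaced mass of the good planes is $O(r^2)$, uniformly in the scale.

Let $\sigma_I$ be the weak limit of $r^{-2}\int_{\mathcal G_I}\mu_{I,z}\,dz$ on the set $\{x\ne y\}$. Then $\int\Delta^2d\sigma_I<\infty$. We claim that
\begin{equation}\label{eq:finite}
\sigma_I\big(\{y\in[-2,2]^n\}\big)<\infty .
\end{equation}

Let $\gamma_x(y)$ be a smooth family of $k$-forms, not necessarily closed, with compact support in $\{x,y\in(-3,3)^n,\ x\neq y\}$. Apply \eqref{eq:box} to $\gamma_{x_0}$ and to the box with corner $x_0$, directions $K$ and a small fixed side length. Integrate over those $x_0$ for which the box is good. By uniform integrability, the good faces of the remaining boxes contribute $o(r^2)$. Divide by $r^2$, let $i\to\infty$, and then differentiate by letting the side length tend to $0$. We obtain
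\[
\sum_{a\in K}\pm\int(\partial_{x_a}\gamma_x)(\eta)\,d\sigma_{K\setminus a}=0 .
\]

Let $\chi\ge0$ be $1$ on $[-2,2]^n$ and be supported in $(-5/2,5/2)^n$. For $a\notin I$ and $\delta>0$ take $K=I\cup\{a\}$ and
\[
\gamma_x=\chi(y)\,\zeta(4w)\,w_aH_\delta(w)\,dy^I,\qquad H_\delta(w)=\frac{|w|^2}{\delta^2+|w|^2}.
\]
This is allowed, because an additional cutoff at the diagonal can be removed by the finiteness of $\int|w|^2d\sigma_{I'}$. We have $\sum_{a\notin I}\partial_a(w_aH_\delta)\ge H_\delta$ and $|\nabla(w_aH_\delta)|\le CH_\delta$. Moreover, $dy^I(\eta)$ equals $|e_I|^{-1}+O(\Delta)$ on $\A_I$, and it is $O(\Delta)$ on the other $\A_{I'}$. Sum over $a$ and $I$. By the Cauchy--Schwarz inequality, the finite number $A_\delta=\sum_I\int\chi(y)\zeta(4w)H_\delta\,d\sigma_I$ satisfies $A_\delta\le C+C\sqrt{A_\delta}$, with $C$ independent of $\delta$. Letting $\delta\to0$ proves \eqref{eq:finite}.

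\vspace{1ex}
{\bfseries Step 4:} The degree formula for grid planes holds up to $o_*(r^2)$.

Choose a smooth function $\varrho\ge0$ with $|\varrho'|\le1$, with $\varrho(s)=s$ for $s\le1$, and with $\varrho(s)=0$ for $s\ge4$. Define $\Pi_x:M\to M$ by
\[
\Pi_x(\exp_xu)=\exp_x\big(d\cdot\varrho(|u|/d)\,u/|u|\big)\quad\text{for }|u|\le4d,
\]
and by $\Pi_x=x$ elsewhere. This map is the identity for $|u|\le d$. It takes values in $B_{2d}(x)$, and it is $(1+Cd^2)$-Lipschitz. It pulls back closed forms on this ball to exact forms on $M$.

Let $\pi:\R^n\to\R^k$ be linear, with $\pi(x',0)=x'$, and close to the coordinate projection. For $g\in C_c^\infty((-3/2,3/2)^k)$ let $\alpha_g=\pi^*(g\,dy')$, a closed form. For $z\in[-1,1]^{n-k}$ put
\[
\mathcal N(z)=\sup_{\|g\|_{C^2}\le1}\Big|\int\Pi_x^*\alpha_g(\eta)\,d\mu_{I,z}-\int g\Big| .
\]
We claim that
\begin{equation}\label{eq:degree}
\int\mathcal N(z)\,dz=o_*(r^2).
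\end{equation}

Take a partition of unity $(\chi_j)$ on $\R^k$ at scale $d$, with bounded overlap. The form $\omega_{j,z}=\zeta((y''-z)/d)\,\chi_j(\pi y)\,\alpha_g$ is closed near $D_z$. It is supported within distance $Cd$ of a point $x_{j,z}$ that depends affinely on $z$ and has $x_{j,z}''=z$. Fix $a\notin I$ and a large constant $C_1$. Let $Z_j$ be the box with directions $I\cup\{a\}$ and side $C_1d$ whose base lies in $D_z$ and is centred at $x_{j,z}+o$. Here $o$ is uniformly distributed in $[0,d]^k$. Only finitely many $j$ matter. The set $\Omega$ of all $(z,o)$ for which these boxes are good has asymptotically full measure.

On $\Omega$ we apply \eqref{eq:box} to $\omega_{j,z}$ and $Z_j$, and we sum over $j$. The right sides add up to $\int g+o(r^2)$. The integrands on the bases add up to $\Pi_x^*\alpha_g$, except where $d/C\le|u|\le Cd$, and there both are bounded. The other faces contribute only where $d/C\le|u|\le Cd$.

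The corner of $Z_j$ is distributed with density at most $Cd^{-k}$. Its faces have area $O(d^k)$, and each label is relevant for a bounded number of $j$. So the measures of these faces, summed over $j$ and integrated over $\Omega$, are at most $C\sum_{I'}\int_{\mathcal G_{I'}}\mu_{I',z}\,dz$. Therefore
\[
\limsup_i\,r^{-2}\int_\Omega\mathcal N\le C\sum_{I'}\sigma_{I'}\big(\{y\in[-2,2]^n,\ 0<|u|\le Cd\}\big).
\]
By \eqref{eq:finite}, the right side tends to $0$ with $d$.

It remains to treat the complement of $\Omega$. The form $\Pi_x^*\alpha_g$ does not depend on $x$ where $|u|<d$. So \eqref{eq:BV} gives $\operatorname{Var}\mathcal N\le C_dr^2$. Together with the last estimate, this bounds $r^{-2}\mathcal N$ in $BV$ for fixed $d$. Hence these functions are uniformly integrable, and \eqref{eq:degree} follows.

\vspace{1ex}
{\bfseries Step 5:} The rescaled displacement converges to a vector field.

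We claim that there is a vector field $X\in L^2$ such that, for every continuous vector field $X'$,
\begin{equation}\label{eq:strong}
\int_{|u|\le d}|u/r-X'(x)|^2d\mu_i=\int|X-X'|^2dv+o_*(1).
\end{equation}
In a chart, put $X^a=m^{w_a}$. The matrix $m^{w_jw_l}-X^jX^l$ is positive semidefinite, since $m^1=1$. By \eqref{eq:moments} it suffices to show that its diagonal vanishes on $(-1,1)^n$.

Given $a$, choose $I\not\ni a$. For $z\in[-1,1]^{n-k}$ and $o\in[0,1/10]^k$, let $Z$ be the boundary of the rectangular $(k+1)$-cell with base $(o+[-5/2,5/2]^k)\times\{z\}$ and height $1$ in the direction $e_a$. Step 2 applies to $Z$ without change, and $Z$ is good for asymptotically all $(z,o)$. Take $s=1/10$ in \eqref{eq:split}, and let $T$ be the part of $T'$ in $(-2,2)^k\times B_{1/2}(z)$. Then $T$ has no boundary over $(-2,2)^k$, and it projects with degree one.

Up to a current of mass $Ce(Z)$, $T$ is the image of that part of $D_z$ on which $|u|$ is below a small fixed constant. Adding this image and this current without cancellation, we get an oriented integral varifold $\varpi$ with associated current $T$. In the Euclidean metric of the chart, $\int|\eta-e_I|^2d\varpi\le Ce(Z)$.

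Divide $[-1,1]^k$ into cubes $Q$ of side $\delta$, and let $E_Q$ be the part of the last integral that lies over $Q$. Let $\ell$ be the height $y_a-x_a$ above $D_z$, truncated at $\pm C_0d$. We show that for large $i$ there are numbers $c_Q$ with
\begin{equation}\label{eq:poincare}
\int_{y'\in Q}(\ell-c_Q)^2d\varpi\le C(\delta^2+d^2)E_Q .
\end{equation}
This is a variant of the slicing estimate of \cite{JS}. Let $Q'\subset Q$ be the set over which $\varpi$ has exactly one sheet, and let $\ell'$ be the value of $\ell$ on this sheet. Over the rest of $Q$, at least a third of the sheets are negatively oriented. So the mass of $\varpi$ exceeds $|Q'|$ by at most $CE_Q$, and $|Q'|\ge|Q|/2$.

Let $c_Q$ be a median of $\ell'$. Let $\theta_s$ be the multiplicity of the projection of $T\llcorner\{\ell>s\}$ to $Q$. On $Q'$ it is the indicator function of $\{\ell'>s\}$. For $s>c_Q$ it vanishes on a quarter of $Q$, so the Poincar\'e inequality in $BV$ gives $|\{\ell'>s\}|\le C\delta\,|D\theta_s|(Q)$. Similarly, $|\{\ell'<s\}|\le C\delta\,|D\theta_s|(Q)$ for $s<c_Q$. Multiply by $2|s-c_Q|$, integrate, and use the coarea formula:
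\[
\int_{y'\in Q}(\ell-c_Q)^2d\varpi\le C\delta\int_{y'\in Q}|\ell-c_Q|\,|\eta-e_I|\,d\varpi+Cd^2E_Q .
\]
The Cauchy--Schwarz inequality now gives \eqref{eq:poincare}.

Choose $\chi_Q\in C_c^\infty(\operatorname{int}Q)$ with $0\le\chi_Q\le1$, from a countable family increasing to $1$. For $p=0,1,2$ put
\[
A_{p,Q}(z)=\int_{|u|\le d}\chi_Q(x')\,(w_a/r)^p\,|e_I|^{-1}d\mu_{I,z}.
\]
For small $d$ and good $Z$, \eqref{eq:poincare} implies
\[
\sum_Q\big(A_{2,Q}-A_{1,Q}^2/A_{0,Q}\big)\le C(\delta^2+d^2)\,e(Z)/r^2,
\]
and all summands are nonnegative.

Write $e_I=e_l\wedge e_J$. By \eqref{eq:errors}, $A_{p,Q}$ differs by $o_*(1)$ in $L^1(dz)$ from the integral of the exact forms $\chi_Q(x')\,d_y\big(\zeta(w/d)(w_a/r)^pw_l\,dy^J\big)$. These are the families mentioned in Step 2. Hence \eqref{eq:moments} shows that $A_{p,Q}=\int\chi_Q\,m^{w_a^p}dx'+o_*(1)$ in $L^1(dz)$. Fatou's lemma and the Cauchy--Schwarz inequality give
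\[
\sum_Q\int\!\!\int\chi_Q\big(m^{w_a^2}-(X^a)^2\big)\,dx'dz\le C\delta^2 .
\]
Let the $\chi_Q$ increase to $1$, and let $\delta\to0$. This proves \eqref{eq:strong}.

\vspace{1ex}
{\bfseries Step 6:} We construct calibrating forms.

From now on $\mu=\mu_i$ again. Let $\lambda\mapsto\omega^0_\lambda\in\Lambda^kT_x^*M$ be smooth. We claim that there is a smooth family of closed forms $\omega_\lambda$, defined on balls of a fixed radius about $x$ and equal to $\omega_\lambda^0$ at $x$, such that
\begin{align}
\int(\varphi^*\omega_\lambda)(\xi)\,dv&=\int\omega^0_\lambda(\xi)\,dv\quad\text{for diffeomorphisms $\varphi$ near the identity},\label{eq:cal1}\\
\int\Pi_x^*\omega_\lambda(\eta)\,d\mu&=\int\omega^0_\lambda(\xi)\,dv+o_*(r^2).\label{eq:cal2}
\end{align}

Two kinds of families satisfy these identities. The first are the balanced families of closed forms. For them all four integrals vanish, by the definition and by (L1). The second are the families that equal $\alpha_g$ on one $\A_I$ and vanish elsewhere, where $g$ depends on $x''$ and is defined by $g(\pi x)=f(x)$ for some $f\in C_c^\infty((-1,1)^n)$. For them, \eqref{eq:cal1} is the degree formula on each plane, and \eqref{eq:cal2} follows from \eqref{eq:degree}.

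For fixed $I$, finitely many of the forms $\pi^*dy'$ span $\Lambda^k\R^n$. So, by a partition of unity, there is a finite sum $\omega'$ of families of the second kind such that $\int\xi\otimes(\omega^0_\lambda-\omega'_\lambda(x))\,dv_x=0$ for all $x$. Extend $\omega^0_\lambda-\omega'_\lambda(x)$ with constant coefficients in normal coordinates at $x$. This is a family of the first kind. Adding it to $\omega'$ proves the claim.

We apply this to $\omega^0_\lambda=\langle\xi,\cdot\,\rangle$. After parallel transport to $x$, the form $\omega_\lambda$ has an expansion
\[
\langle\xi,\cdot\,\rangle+B_\lambda(u)+B'_\lambda(u,u)+O(|u|^3).
\]
By Lemma \ref{lem:alg} and a partition of unity, we can add a balanced family of closed forms vanishing at $x$ so that the covector $B_\lambda(\cdot)(\xi)$ depends only on $x$. Differentiating \eqref{eq:cal1} along $\varphi^Y_t$ gives $\int B_\lambda(Y)(\xi)\,dv=-\delta V(Y)=0$ for all $Y$. So this covector vanishes. Since $1-\langle\xi,\xi+b\rangle=|b|^2/2$, we obtain
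\begin{equation}\label{eq:Q}
\begin{split}
1-\omega_\lambda(\eta)&=\tfrac12\mathcal Q_\lambda(u,b)+O(|u|^2\Delta),\\
\mathcal Q_\lambda(u,b)&=|b|^2-2B_\lambda(u)(b)-2B'_\lambda(u,u)(\xi).
\end{split}
\end{equation}
In particular, $\omega_\lambda$ has comass at most $1+C|u|^2$. Expanding \eqref{eq:cal1} to second order along $\varphi_t^Y$ gives
\begin{equation}\label{eq:QJ}
\delta^2V(Y,Y)=\int\mathcal Q_\lambda(Y,b_Y)\,dv
\end{equation}
for smooth $Y$, and hence for all $Y\in H^1$.

\vspace{1ex}
{\bfseries Step 7:} We show that $X=0$, and we conclude.

The projections of $r^{-1}b\,1_{|u|\le d}\,\mu$ to $\A$ converge weakly to $\bar b\,v$. Here $\bar b\in L^2(v)$ is independent of $d$ and orthogonal to $\xi$. Take $\omega^0$ with $\omega^0_\lambda(\xi)=0$. Then $\omega_\lambda(\eta)=\omega^0_\lambda(b)+\ell_\lambda(u)+O(\Delta^2)$ with covectors $\ell_\lambda$. The first order terms of \eqref{eq:cal2} and \eqref{eq:cal1} give
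\[
\int\omega^0_\lambda(\bar b)+\ell_\lambda(X)\,dv=0,\qquad\int\omega^0_\lambda(b_Y)+\ell_\lambda(Y)\,dv=0\quad\text{for smooth }Y .
\]
Approximating $X$ in $L^2$ by smooth fields, we see that $b_X=\bar b$ in the sense of distributions. On the component $\G$ this implies $\nabla^\circ X\in L^2$, and so $X\in H^1$. Thus $\bar b=b_X$ holds $v$-almost everywhere.

Next let $Y\in\Y$. Choose $\omega^0_\lambda$ to agree with $\eta\mapsto\dv_\eta Y(x)$ to first order at $\eta=\xi$. Then $\dv_\eta Y(y)-\omega_\lambda(\eta)=\ell_\lambda(u)+O(\Delta^2)$, with new covectors $\ell_\lambda$. By \eqref{eq:cal1}, $\int\ell_\lambda(Y')\,dv=\delta^2V(Y',Y)$ for all $Y'$. By \eqref{eq:cal2},
\[
0=\delta V(c_i)(Y)=\delta V(Y)+r\int\ell_\lambda(X)\,dv+o_*(r).
\]
Hence $\delta^2V(X,\Y)=0$.

Finally we use the forms of \eqref{eq:Q}. The function $1-\Pi_x^*\omega_\lambda(\eta)$ is given by \eqref{eq:Q} for $|u|\le d$. It is at least $-Cd^2$ for $d\le|u|\le4d$, and it equals $1$ for $|u|\ge4d$. So \eqref{eq:cal2} and \eqref{eq:errors} yield
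\begin{equation}\label{eq:energy}
0\ge\M(c_i)-m\ge\frac12\int_{|u|\le d}\mathcal Q_\lambda(u,b)\,d\mu+\mu\{|u|\ge4d\}+\M(\tau)+o_*(r^2).
\end{equation}
Divide by $r^2$. The term $|b|^2$ is lower semicontinuous, and the other terms of $\mathcal Q$ converge by \eqref{eq:strong}. So \eqref{eq:QJ} gives $\delta^2V(X,X)\le0$. By Fact \ref{fact:Y}, $X$ is a Killing field.

Let $\hat X$ be the vector field on $\G$ induced by its flow. The function $s\mapsto E(\varphi^X_sc_i)$ is minimal at $s=0$. Its derivative there, divided by $2r$, converges to $\int|\hat X|^2dv$, because $(u,b)/r$ converges weakly to $(X,b_X)$. Hence $X=0$.

Now \eqref{eq:strong} gives $\int_{|u|\le d}|u|^2d\mu=o_*(r^2)$. Since $\mathcal Q_\lambda\ge|b|^2/2-C|u|^2$, inequality \eqref{eq:energy} implies
\[
\int_{|u|\le d}\Delta^2d\mu+\mu\{|u|\ge4d\}+\M(\tau)=o_*(r^2).
\]
Adding this estimate for the scales $d$ and $4d$ gives $E(c_i)=o(r_i^2)$. This proves \eqref{eq:goal}.
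\end{proof}

\section{Equidistribution and White's Alternative}\label{sec:appl}

\begin{corollary}
Let $M$ be a closed, connected Riemannian $n$-manifold, and let $1\le k\le n-1$. There are stationary integral $k$-varifolds $V_j$ such that
\[
\lim_{j\to\infty}\frac1{\M(V_j)}\int f\,dV_j=\frac1{\operatorname{vol}(M)}\int f\,dL\qquad\text{for all }f\in C(G(M)).
\]
In particular, there are infinitely many stationary integral $k$-varifolds with distinct connected supports, and the union of these supports is dense in $M$.
\end{corollary}

\begin{proof}
Apply the Theorem to $L$. By monotonicity, the support of $V_j$ has finite $\mathcal H^k$-measure and finitely many components. Each component carries a stationary integral varifold. The union of all these components is dense, and no finite union of them is.
\end{proof}

Every compact Riemannian manifold with boundary is a domain in a closed one, since its metric extends to the double. So the next statement applies in the setting of \cite{White,BR}. We write $\|\delta V\|=\sup_{|X|\le1}\delta V(X)$. For a compact submanifold $\Sigma$ this is $|\partial\Sigma|+\int_\Sigma|H|$.

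\begin{corollary}\label{cor:white}
Let $N$ be a compact subset of a closed, connected Riemannian $n$-manifold $M$, and let $1\le k\le n-1$. Exactly one of the following holds:
\begin{enumerate}[(a)]
\item There is $C$ such that $\M(V)\le C\|\delta V\|$ for all $k$-varifolds $V$ supported in $N$.
\item There are nonzero stationary integral $k$-varifolds $V_j$ in $M$ such that $\|V_j\|(U)/\M(V_j)\to1$ for every open set $U\supset N$.
\end{enumerate}
\end{corollary}

\begin{proof}
By weak compactness, (a) fails if and only if $N$ supports a stationary varifold of mass one, cf.~\cite[Theorem 2.3]{White}. Given such a varifold, the Theorem yields (b). Conversely, if (b) holds, every limit of $V_j/\M(V_j)$ is such a varifold.
\end{proof}

\begin{remark}
In (b) one cannot require the $V_j$ to be supported in $N$, even if $N$ is a strictly convex ball. This is the content of the example of Bangert and R\"ottgen. By the Theorem, their non-rectifiable varifold is nevertheless a limit of normalized stationary integral varifolds in every closed manifold that contains their ball as a domain.
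\end{remark}

\section{Appendix}

\begin{lemma}\label{lem:alg}
Fix a chart and an integer $p\ge0$. Let $\lambda\mapsto q_\lambda$ be a smooth family of homogeneous polynomials of degree $p$ on $\R^n$, supported over $(-3,3)^n$, with $\int q_\lambda\,dv_x=0$ for all $x$. Then there is a balanced family of closed $k$-forms $\theta_\lambda$, with homogeneous coefficients of degree $p$, such that $\theta_\lambda(\xi)=q_\lambda$. Over each $x$, the coefficients of $\theta$ are bounded by a constant times the largest coefficient of $q$ over $x$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ and $\mathcal Z$ be these spaces of polynomials and of closed forms. For every nonzero simple $\xi$, real or complex, the evaluation $\theta\mapsto\theta(\xi)$ maps $\mathcal Z$ onto $\mathcal P$, after complexification in the second case. Indeed, if $\xi=e_1\wedge\dots\wedge e_k$ and $\partial_1\Gamma=q$, we can take $\theta=d\Gamma\wedge dw^2\wedge\dots\wedge dw^k$.

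We claim that the kernel of the contraction $\Lambda_k\R^n\otimes\mathcal Z\to\mathcal P$ is spanned by the tensors $\xi\otimes\theta$ with $\xi$ simple and $\theta(\xi)=0$. Let $\phi$ be a linear functional that vanishes on these tensors. Then $\phi(\xi\otimes\theta)=\phi_\xi(\theta(\xi))$ for a unique $\phi_\xi\in\mathcal P^*$. The existence of $\phi_\xi$ is an algebraic condition on $\xi$, because the evaluation has constant rank. So it persists on the complex Grassmannian. There $\xi\mapsto\phi_\xi$ is holomorphic, and hence constant. Thus $\phi$ factors through the contraction, which proves the claim.

It follows that every element of this kernel can be written as $\int\xi\otimes\theta'_\xi\,d\xi$, with a smooth family satisfying $\theta'_\xi(\xi)=0$ and depending linearly on the element. Now choose $\theta^0_\lambda$ with $\theta^0_\lambda(\xi)=q_\lambda$, using a smooth right inverse of the evaluation. By hypothesis, $\int\xi\otimes\theta^0_\lambda\,dv_x$ lies in the kernel of the contraction. Since $v_x$ has a smooth positive density on the fibre of $\G$, we can cancel this tensor by a correction of the above form on $\G$.
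\end{proof}

\begin{lemma}\label{lem:bounded}
Every stationary varifold $V$ in $M$ is a weak limit of stationary varifolds whose weights have bounded density.
\end{lemma}

\begin{proof}
We use the Riemannian convolution of Greene and Wu \cite{GW}. Let $\psi$ be a smooth radial probability density in the unit ball of $T_xM$ that is positive for $|u|\le1/2$. Let $P_u$ denote parallel transport from $x$ to $\exp_xu$. Put
\begin{align*}
G_tV(f)&=\iint f(\exp_xtu,P_{tu}S)\,\psi(u)\,du\,dV(x,S),\\
X_t(x)&=\int P_{tu}^{-1}X(\exp_xtu)\,\psi(u)\,du,\qquad A_tf(x)=t^{-n}\int_{B_t(x)}f .
\end{align*}
For every varifold $V'$ and small $t$,
\begin{equation}\label{eq:comm}
|\delta(G_tV')(X)-\delta V'(X_t)|\le Ct\int A_t|X|\,d\|V'\| .
\end{equation}
To see this, differentiate $X_t$ in a direction $\mathsf e\in S$, keeping $u$ parallel. The Jacobi field that appears equals $P_{tu}\mathsf e+O(t^2)$, and the derivative of the parallel transport is $O(t)$. The term of size $t^2\nabla X$ has smooth coefficients, so an integration by parts in $u$ turns it into a term of size $t|X|$.

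Put $a(t)=\int A_t|X|\,d\|V\|$. Since $V$ is stationary and $A_tA_s\le CA_{s+t}$, estimate \eqref{eq:comm} gives
\begin{equation}\label{eq:comm2}
|\delta(G_tV)(X)|\le Ct\,a(t),\qquad|\delta(G_sG_tV)(X)|\le C(s+t)\,a(s+t).
\end{equation}

Let $f\in C(G(M))$ have nonnegative integral over all stationary varifolds of bounded density. By the Hahn--Banach theorem it suffices to show that $V(f)\ge0$. Apply the minimax theorem to $V'(f-\dv_SX)$ on the compact convex set $\{\|V'\|\le\operatorname{vol}\}$. We obtain smooth fields $X_j\perp\mathfrak k$ and continuous functions $h_j\ge0$ on $M$ with
\[
\dv_SX_j\le f+h_j\quad\text{on }G(M),\qquad\|h_j\|_{L^1}\to0 .
\]
We claim that the corresponding functions $a_j$ satisfy $\limsup_ja_j(t)\le C$, with $C$ independent of $t$. Granting this, \eqref{eq:comm2} gives $G_tV(f)\ge-Ct$, since $G_tV$ has bounded density. So $V(f)\ge0$.

To prove the claim we drop $j$. Let $D$ be the symmetric part of $\nabla X$, let $F=\sup|f|+h$, and let $B=(F/k)\langle\cdot,\cdot\rangle-D$. The trace of $B$ on every $k$-plane is nonnegative. Since $k<n$, this implies $|B|\le C\tr B$. As $\int\tr D=0$, we get $\|D\|_{L^1}\le C$. The field $X\perp\mathfrak k$ is recovered from $D$ by an operator of order $-1$, so $\|X\|_{L^1}\le C$.

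Let $u$ be a unit vector whose projection to $S$ has squared length at most $1/(2k)$. On $S\oplus\R u$ the form $B'=(\tr_{S\oplus\R u}B)\langle\cdot,\cdot\rangle-B$ is nonnegative. Its value on the unit normal of $S$ is $\tr_SB$. Hence $B'(u,u)\le2\tr_SB+\frac1k\tr B'$, which means $B(u,u)\ge-2\tr_SB$. Therefore
\[
D(u,u)\le3F-2\dv_SX .
\]
The right side is always nonnegative.

Fix a small $T>0$. Integrate this inequality along the geodesics $\exp_xsu$, $0\le s\le T$, with $S$ transported in parallel. For $|u|\le1$ in a symmetric open cone we obtain
\[
-\langle X(x),u\rangle\le|X(\exp_xTu)|+\int_0^T(3F-2\dv_{P_{su}S}X)\,ds .
\]
So $|X(x)|$ is at most a constant times the $\psi$-average of the right side. Integrating against $G_tV$ and using \eqref{eq:comm2}, we find for $t_0\le t\le T$
\[
a(t/2)\le C_T+C_{t_0}\|h\|_{L^1}+C\int_0^T(s+t)\,a(s+t)\,ds .
\]
Also $a\le C_T$ on $[T/2,2T]$. If $T$ is small, the last term can be absorbed into the supremum of $a$ over $[t_0/2,2T]$. So this supremum is at most $C_T+C_{t_0}\|h\|_{L^1}$. This proves the claim.
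\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]\hfill

{\bfseries Step 1:} We achieve (V1).

By Lemma \ref{lem:bounded} we may assume that $\|V\|$ has bounded density. Then \eqref{eq:comm} gives $|\delta(G_tV)(X)|\le Ct\|X\|_{L^1}$. Average $G_tV$ over the rotations of each tangent space, with a smooth conjugation invariant density concentrated near the identity. The result has a smooth density on $G(M)$. The first variation depends only on the fibre integral of the orthogonal projections onto the planes. For $G_tV$ this is a smooth tensor, and the averaging changes it arbitrarily little in $C^1$. Now add $\epsilon V^{gr}$ with small rational $\epsilon$. We obtain a varifold $V'$ close to $V$, with $\delta V'(X)=\int\langle F,X\rangle$ for a smooth field $F$ that is uniformly small.

The form $\int\dv_SY\dv_SX\,dL$ is elliptic with kernel $\mathfrak k$, and $\delta V'$ vanishes on $\mathfrak k$. So there is a smooth $Y$ such that $V'+(\dv_SY)L$ has zero first variation. By $W^{2,p}$-estimates, $\|Y\|_{C^1}\le C\sup|F|$. Adding a small multiple of $L$ gives a stationary varifold that satisfies (V1).

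\vspace{1ex}
{\bfseries Step 2:} We achieve (V2).

Let $\mathcal S$ be the space of signed measures $\sigma L$ with smooth $\sigma$ and zero first variation. We claim that for every smooth $X\notin\mathfrak k$ there is $W\in\mathcal S$ with $\delta^2W(X,X)\ne0$.

Let $D$ be the symmetric part of $\nabla X$. Suppose that $\sigma$ is orthogonal, in each fibre, to all functions $S\mapsto\tr_SB$. Then $W=\sigma L\in\mathcal S$, and expanding the area element gives
\[
\delta^2W(X,X)=\int\big((\tr_SD)^2-2\,|D|_{S\times S}|^2\big)\,dW .
\]
If this vanishes for all such $\sigma$, then the integrand is of the form $\tr_SB$ in each fibre. Take $S=S'\oplus\R u$, where $u$ runs through a unit circle orthogonal to the $(k-1)$-plane $S'$. We see that $D(u,u)^2$ is a trigonometric polynomial of degree at most $2$. So $D(u,u)$ is constant on every such circle, and $D=\phi\langle\cdot,\cdot\rangle$ for a function $\phi\not\equiv0$. Then the flow of $X$ is conformal. As the total volume does not change, $\delta^2L(X,X)=k(k-n)\int\phi^2\ne0$. This proves the claim.

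Let $V$ be stationary and satisfy (V1). Among its perturbations by elements of $\mathcal S$ with $\sup|\sigma|$ less than a given small number, choose one for which the kernel of the second variation has the least dimension. Call it $V$ again. Suppose that this kernel contains some $X\notin\mathfrak k$. Then $X$ is smooth by elliptic regularity, and we choose $W$ as in the claim. For small $s$, the kernel of $\delta^2(V+sW)$ has at least the same dimension. So, by Fact \ref{fact:garding} and Rellich's theorem, $X$ is a weak $H^1$-limit of elements $X_s$ of these kernels, along a sequence $s\to0$ with $s\neq0$. But
\[
0=\delta^2(V+sW)(X_s,X)=s\,\delta^2W(X_s,X).
\]
Hence $\delta^2W(X,X)=0$, a contradiction. Thus $V$ satisfies (V2).
\end{proof}

\end{document}
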